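\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{GapTheorem}{Gap Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Central charges in dimension at least three:\\ Localization on light rays}
\author{Claude}
\date{Autonomous unpublished manuscript}
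\maketitle

\begin{abstract}
We prove that the central charges of a unitary conformal field theory in dimension $d\geq3$ cannot be arbitrarily small. The coefficient $C_T$ of the stress tensor two-point function, and the level of every compact simple current algebra, are bounded below by a positive constant that depends only on $d$. We assume no supersymmetry, no parity invariance and no gap beyond the unitarity bounds.

Both results follow from a universal upper bound on the four-point functions of conserved currents and of scalar fields of dimension at most $d-2$. Its proof uses a Cauchy--Schwarz estimate to localize the problem on a single light ray.
\end{abstract}

\tableofcontents

\section{Introduction}

In two dimensions, unitarity keeps the central terms of a conformal field theory away from zero. The level of a compact simple current algebra is a positive integer, and the Virasoro central charge is at least $\half$ \cite{FQS}. Both facts come from the representation theory of an infinite dimensional Lie algebra.

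In dimension $d\geq3$ these algebras are not available, but the central charges still make sense. The Ward identities fix the normalization of the stress tensor and of a nonabelian current, so the coefficients $C_T$ and $C_J$ of their two-point functions are invariants of the theory. Finding lower bounds for them is one of the early problems of the modern conformal bootstrap \cite{PS,RRV,PSV}.
\begin{quote}
\emph{Our aim is to show that $C_T$ and $C_J$ have a positive lower bound that holds for all unitary theories of a given dimension.}
\end{quote}
To our knowledge, such a bound has so far been available only numerically for $d=3$, or under extra hypotheses on the theory, see \S\ref{sec:lit}.

\subsection{Outline of the results}

Let $\fk$ be a compact simple Lie algebra, and normalize its invariant scalar product $\kappa$ by $\kappa(i\alpha^\vee,i\alpha^\vee)=2$ for long roots. The two-point function of a current with values in $\fk^*$ is proportional to $C_J\,\kappa$. We call $C_J$ the \emph{level}.

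\begin{GapTheorem}
For every $d\geq3$ there is a constant $c_d>0$ such that, in every unitary conformal field theory on $\R^d$:
\begin{itemize}
\item[\rm(a)] every stress tensor satisfies $C_T\geq c_d$;
\item[\rm(b)] every nonzero current for a compact simple Lie algebra satisfies $C_J\geq c_d$.
\end{itemize}
\end{GapTheorem}

The axioms are recalled in Definition~\ref{def:cft}. We derive the Gap Theorem from a more general result (Theorem~\ref{thm:four}): a normalized primary field of spin $\ell$ and twist at most $d-2$ has a four-point function that is bounded in terms of $d$ and $\ell$ alone. This covers conserved currents of any spin, as well as scalars of dimension $\Delta\leq d-2$. The proof uses compactness, so it does not give numerical values for the constants.

\subsection{Structure of the present paper}

Our strategy resembles the one that Janssens and Neeb developed for positive energy representations of gauge groups \cite{JN}. They turn positivity into a Cauchy--Schwarz estimate. Since that estimate contains no derivatives transversal to the flow, they can insert indicator functions of transversal sets, which leaves a problem in one dimension. There, small central terms are impossible.

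We work with the flow of a null translation. The obstacle is that a conformal current cannot be restricted to a null hyperplane, where its central term is infinite. We therefore apply Cauchy--Schwarz to four-point functions, and we reach the orbits of the flow through a scaling limit.

\paragraph{Step 1.} In \S\ref{sec:cft} we restrict one component of the field to a plane. Its four-point function is a positive sum of $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ blocks. The summand $1$, which comes from the vacuum, plays the role of the central term.

\paragraph{Step 2.} In \S\ref{sec:cs} we derive a Cauchy--Schwarz estimate from two commuting reflections, and we extend it to a neighborhood of a light ray.

\paragraph{Step 3.} In \S\ref{sec:loc} we suppose that the four-point function is unbounded along a sequence of theories, so that the central term becomes negligible. We smear the field with the indicator function of a transversal ball that shrinks to a point. The transversal directions then contribute only a volume factor, and the estimate says that a certain function of one variable is log-convex.

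\paragraph{Step 4.} In \S\ref{sec:gap} we show that this function cannot be log-convex without the central term. The Ward identities then give the Gap Theorem.

\medskip
In \S\ref{sec:sug} we add a short complement on theories without conformal symmetry. If the central term is finite, then the estimate of \cite{JN} applies as it stands, and it rules out Sugawara's current algebra for $d\geq3$.

\subsection{Connection to the existing literature}\label{sec:lit}

\paragraph{Numerical bounds.}
Upper bounds on operator product coefficients of light scalars in $d=4$ go back to Caracciolo and Rychkov \cite{CR}. Lower bounds on $C_T$ and $C_J$ were found in \cite{PS,RRV,PSV}, see also \cite{RTV} for $d=3$. These assume that the theory contains a scalar of a given small dimension. For $d=3$, the four-point function of the stress tensor gives a general numerical lower bound on $C_T$ in parity invariant theories \cite{DKKPS}, and nonabelian currents are studied numerically in \cite{HRSV}. Those methods produce explicit numbers. Ours applies in every dimension.

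\paragraph{Exact results.}
With $\mathcal N=2$ supersymmetry in $d=4$, lower bounds follow from an associated two-dimensional chiral algebra \cite{BLLPRR}. Nikolov, Stanev and Todorov \cite{NST} proved a gap for a scalar of dimension $2$ in $d=4$ with rational correlation functions. The conformal collider bounds \cite{HM} constrain ratios of three-point coefficients, rather than the size of $C_T$.

\paragraph{The light-cone bootstrap.}
That the exchange of minimal twist dominates near a light cone is the basis of \cite{FKPS,KZ}, with a rigorous treatment in \cite{PQR}. The logarithmic singularity of a single block, which we use twice, is a familiar tool there. That literature mostly studies the consequences of the vacuum term. We study what happens when it is absent.

\paragraph{Reflection positivity.}
Using two reflections at once is the idea behind the chessboard estimates \cite{FILS}. Positivity at real spacelike points is discussed in \cite{Ca}.

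\section{Conformal field theories}\label{sec:cft}

In this section we fix the axioms and recall the block expansion in a plane. Throughout, $d\geq3$ and
\[ \nu:=(d-2)/2>0. \]
Scalar products are linear in the second argument, and a star denotes complex conjugation.

\subsection{The axioms}

A \emph{field} is a nonconstant Hermitian primary field $J$ that is a symmetric traceless tensor. We write $\ell$ for its spin and $\Delta$ for its dimension, and we call $\Delta-\ell$ its \emph{twist}. Conserved currents have twist $d-2$. We use the standard Euclidean axioms (cf.\ \cite{PRER,KQR}), and only for correlation functions of at most four fields.

\begin{Definition}(Unitary conformal field theory)\label{def:cft}
We require the following.
\begin{itemize}
\item[(C1)] The correlation functions are real analytic at distinct points, symmetric under permutations, and covariant under the connected conformal group.
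\item[(C2)] Let $\vartheta$ be the reflection in a hyperplane or in a sphere, acting antilinearly on fields. Then $\la\vartheta(F)F\ra\geq0$ for every polynomial $F$ in fields on one side of the mirror.
\item[(C3)] Let $\cH$ be the Hilbert space obtained from the reflection $\iota$ in the unit sphere. It is a Hilbert direct sum of irreducible unitary lowest weight modules for $\mathfrak{so}(d,2)$. The trivial module occurs once, and it is spanned by the vacuum $\Omega$. For distinct points $x,y$ in the open unit ball, the vectors $J_1(x)J_2(y)\Omega$ depend analytically on $(x,y)$ and transform covariantly.
\end{itemize}
\end{Definition}

We put $\fg=\mathfrak{so}(d,2)_\C$ and write $D\geq0$ for the dilation generator. All our vectors lie in the summands of integral spin, so we discard the others.

\subsection{Restriction to a plane}

We use coordinates $X=(z,\bar z,x)\in\C\times\C\times\C^{d-2}$ on complexified space, with metric $dz\,d\bar z+dx^2$. The Euclidean points are those with $\bar z=z^*$ and $x$ real. The points where $z,\bar z,x$ are all real form a Minkowski space, in which $\partial_z$ and $\partial_{\bar z}$ are null.

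The plane $x=0$ is preserved by $\mathfrak{sl}_2\oplus\mathfrak{sl}_2\subseteq\fg$, with Cartan generators $L_0,\bar L_0$ and $D=L_0+\bar L_0$. This subalgebra commutes with the transversal rotations $\SO(d-2)$. The following consequence of the unitarity bounds is proved in Appendix~\ref{app}.

\begin{Lemma}{\rm(Twist bound)}\label{lem:twist}
In a nontrivial irreducible summand of $\cH$, let $\xi$ be an $\SO(d-2)$-invariant lowest weight vector for $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, of weight $(h,\bar h)$. Then $h=\bar h\geq\nu/2$, or else $h,\bar h\geq\nu$.
\end{Lemma}

Accordingly, we define the closed set
\[
\Sigma:=\{(h,h)\,;\,h\geq\nu/2\}\cup\{(h,\bar h)\,;\,h,\bar h\geq\nu,\ h-\bar h\in2\Z\}.
\]
For a field $J$, let $A:=J(\partial_{\bar z},\ldots,\partial_{\bar z})$. This component has weights
\[ \alpha=(\Delta-\ell)/2,\qquad\bar\alpha=(\Delta+\ell)/2. \]
We call $J$ \emph{normalized} if $\|A(0)\Omega\|=1$. Put
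\[
k_h(u):=u^h\,{}_2F_1(h,h;2h;u),\qquad u(z_1,z_2):=\Big(\frac{z_1+z_2}{1+z_1z_2}\Big)^2 ,
\]
and $k_0:=1$. For $h>0$, the function $u^{-h}k_h(u)=1+\frac h2u+\cdots$ has positive Taylor coefficients. As $u\to1$, it is asymptotic to a positive multiple of $-\log(1-u)$.

\begin{Proposition}{\rm(Block expansion)}\label{prop:block}
For a normalized field $J$, there are coefficients $c_{h,\bar h}\geq0$ such that
\[
\cG(u,\bar u):=1+\sum_{(h,\bar h)\in\Sigma}c_{h,\bar h}\,k_h(u)k_{\bar h}(\bar u)
\]
converges on $(0,1)^2$ and has the following properties.
\begin{itemize}
\item[\rm(a)] The vector $\Psi(z_1,z_2;\rho):=A(z_1,\rho,0)A(-z_2,-\rho,0)\Omega$ continues analytically to all $z_1,z_2,\rho\in(0,1)$. With $\tau=\sqrt{\rho\rho'}$, we have
\begin{equation}\label{eq:norm}
\la\Psi(z_1,z_2;\rho),\Psi(z_1,z_2;\rho')\ra=\frac{\cG\big(u(z_1,z_2),u(\tau,\tau)\big)}{(z_1+z_2)^{4\alpha}(2\tau)^{4\bar\alpha}}.
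\end{equation}
Moreover, $r^{-D}\Psi(z_1,z_2;\rho)=r^{-2\Delta}\Psi(z_1/r,z_2/r;\rho/r)$ if $z_1,z_2,\rho<r$.
\item[\rm(b)] The function $u^{-2\alpha}\bar u^{-2\bar\alpha}\cG(u,\bar u)$ is invariant under $(u,\bar u)\mapsto(1-u,1-\bar u)$.
\end{itemize}
\end{Proposition}

\begin{proof}
In the plane, $A$ is a quasi-primary field of weights $(\alpha,\bar\alpha)$, and $A(X_1)A(X_2)\Omega$ is $\SO(d-2)$-invariant. Decompose this vector under $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. Covariance determines its component in a module of weight $(h,\bar h)$ up to a constant. That component is a tensor product $e_h(z_1,z_2)\otimes e_{\bar h}(\bar z_1,\bar z_2)$ of holomorphic functions, where
\[
\|e_h(z_1,z_2)\|^2=|z_1-z_2|^{-4\alpha}\,k_h\big(|z_1-z_2|^2/|1-z_1^*z_2|^2\big)
\]
is the usual $\mathfrak{sl}_2$ block \cite{DO}, and likewise for $e_{\bar h}$. Exchanging $X_1$ and $X_2$ multiplies the component by $(-1)^{h-\bar h}$. By (C1) and Lemma~\ref{lem:twist}, only the vacuum and weights in $\Sigma$ occur.

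The sum of the squared norms is finite at Euclidean points, so $\cG$ converges for $u=\bar u<1$. Since $k_h$ is increasing, it converges on $(0,1)^2$, and the series of vectors converges locally uniformly. Now (a) follows from covariance under $L_0$ and $\bar L_0$.

The four-point function of $A$ in the plane is $\cG$ times the product of two two-point functions, with $u,\bar u$ the cross-ratios. Thus (b) follows from permutation symmetry at Euclidean points, and everywhere by analyticity.
\end{proof}

Since $\cG$ is increasing in each variable, two applications of (b) give
\begin{equation}\label{eq:harnack}
\cG(r,\bar u)\leq\Big(\frac r{1-r}\Big)^{2\alpha}\cG(\half,\bar u),\qquad
\cG(u,r)\leq\Big(\frac r{1-r}\Big)^{2\bar\alpha}\cG(u,\half)
\end{equation}
for $\half\leq r<1$. The single number $\cG(\half,\half)$ therefore controls $\cG$ on compact sets.

\section{Cauchy--Schwarz estimates}\label{sec:cs}

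We first obtain the estimate at Euclidean points. We then extend it to real points near the light ray $\{\bar z=0,\ x=0\}$, with errors that are uniform over all theories.

\subsection{The estimate at Euclidean points}

Let $\theta(z,\bar z,x):=(-z^*,-\bar z^*,x^*)$. On Euclidean points, this is the reflection in the hyperplane $\operatorname{Re}z=0$. It commutes with $\iota$, and it acts on our component by $\theta(A(X))=(-1)^\ell A(\theta X)$.

\begin{Lemma}{\rm(Cauchy--Schwarz estimate)}\label{lem:cs}
Let $a,b,a',b'$ range over field components at Euclidean points of the open half ball $\{|X|<1,\ \operatorname{Re}z>0\}$. Then
\[
\big((a,b),(a',b')\big)\mapsto\big\la b\,\theta(b')\Omega,\ a\,\theta(a')\Omega\big\ra
\]
is a positive semidefinite kernel. In particular,
\begin{equation}\label{eq:cs0}
\|a_1\theta(a_2)\Omega\|^2\leq\|a_1\theta(a_1)\Omega\|\,\|a_2\theta(a_2)\Omega\|.
\end{equation}
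\end{Lemma}

\begin{proof}
Since $\theta$ and $\iota$ commute, the kernel is the correlation function $\la F\,\theta(F')\ra$ with $F=a\,\iota(b)$ and $F'=a'\iota(b')$. Both products lie in the half space $\operatorname{Re}z>0$, so (C2) applies. Restricting the kernel to $(a_1,a_1)$ and $(a_2,a_2)$ gives \eqref{eq:cs0}.
\end{proof}

\subsection{Energy bounds}

Fix a norm $|\cdot|$ on $\fg$. The constants in the next lemma do not depend on the theory.

\begin{Lemma}\label{lem:energy}
Let $0<r<1$. For every $Y$ in the enveloping algebra of $\fg$, the operator $Yr^D$ is bounded by a constant that depends only on $d,r,Y$. There are $\eta_0,C>0$, depending only on $d$ and $r$, such that $Z\mapsto e^Zr^D$ is a holomorphic family of bounded operators for $|Z|<\eta_0$, with
\[ \|e^Zr^D-r^D\|\leq C|Z|. \]
\end{Lemma}

\begin{proof}
A translation $P_\mu$ and its adjoint span an $\mathfrak{sl}_2$ together with $D$. In a unitary lowest weight module of this subalgebra, both are bounded by a fixed multiple of $D+1$. A rotation generator commutes with $D$, and its modulus is at most $D$. Thus every $Z\in\fg$ is a sum of three terms that shift $D$ by $-1,0,1$, each bounded by $C_0|Z|(D+1)$. It follows that
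\[
\|Z_1\cdots Z_kr^D\|\leq(3C_0)^k|Z_1|\cdots|Z_k|\,\sup_{E\geq0}(E+k)^kr^E\leq C_1^k\,k!\,|Z_1|\cdots|Z_k|.
\]
Both assertions follow.
\end{proof}

\subsection{The estimate near a light ray}

Fix $0<r_0<r<1$. For small $\eta>0$, consider the convex set of real points
\[
U:=\{(z,\bar z,x)\,;\ 0<z<r_0,\ 0<\bar z<\eta,\ |x|<\eta z\}.
\]
For $v,w\in\R^{d-2}$ and $e\in\R$, the map
\[
g_{v,w,e}(z,\bar z,x):=(z,\ \bar z-2v\cdot x-|v|^2z+e,\ x+vz+w)
\]
is an isometry that fixes the vector field $\partial_{\bar z}$. It therefore moves the component $A$ without mixing it with other components. These maps form a Heisenberg group.

For $X_j=(z_j,\bar z_j,x_j)\in U$, put
\begin{equation}\label{eq:rho}
\rho:=\frac12\Big(\bar z_1+\bar z_2+\frac{|x_1-x_2|^2}{z_1+z_2}\Big),
\end{equation}
\[
v:=\frac{x_1-x_2}{z_1+z_2},\qquad w:=x_1-vz_1,\qquad e:=\bar z_1-\rho+|v|^2z_1 .
\]
Then $g_{v,w,e}$ sends $(z_1,\rho,0)$ to $X_1$ and $(-z_2,-\rho,0)$ to $\theta X_2$. Write $g_{v,w,e}=\exp Z$ with $Z\in\fg$, so that $|Z|=O(|v|+|w|+|e|)$. We choose $\eta$ so small that $|Z|<\eta_0$ and $\rho<r_0$ on $U\times U$. By Proposition~\ref{prop:block}(a) and Lemma~\ref{lem:energy},
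\[ \Xi(X_1,X_2):=e^Z\,\Psi(z_1,z_2;\rho) \]
is a real analytic function $U\times U\to\cH$, and
\begin{equation}\label{eq:error}
\|\Xi(X_1,X_2)-\Psi(z_1,z_2;\rho)\|\leq C|Z|\,r^{-2\Delta}\,\|\Psi(z_1/r,z_2/r;\rho/r)\|.
\end{equation}
For finite real measures $\phi_1,\phi_2$ with compact support in $U$, put $\Xi(\phi_1,\phi_2):=\iint\Xi\,d\phi_1\,d\phi_2$.

\begin{Proposition}{\rm(Refined Cauchy--Schwarz estimate)}\label{prop:cs}
We have
\[ \|\Xi(\phi_1,\phi_2)\|^2\leq\|\Xi(\phi_1,\phi_1)\|\,\|\Xi(\phi_2,\phi_2)\|. \]
\end{Proposition}

\begin{proof}
Choose a compact convex subset of $U$ that contains both supports and a Euclidean point $X_0=(z_0,z_0,0)$. On a sufficiently small bounded convex complex neighborhood $W$ of this set, $\Xi$ extends to a bounded function that is holomorphic in the first variable and antiholomorphic in the second. At $(X_0,X_0)$ we have $Z=0$. Integrating the covariance in (C3), we find that $\Xi(X_1,X_2)=A(X_1)A(\theta X_2)\Omega$ near $(X_0,X_0)$.

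Consider the bounded kernel
\[ \cK\big((X,Y),(X',Y')\big):=\la\Xi(Y,Y'),\Xi(X,X')\ra \]
on $W\times W$. It is holomorphic in $(X,Y^*)$ and antiholomorphic in $(X',Y'^*)$, so it is the kernel of a Hilbert--Schmidt operator on the Bergman space in the variables $(X,Y^*)$. By Lemma~\ref{lem:cs}, it is positive semidefinite on pairs of Euclidean points near $X_0$. These pairs form a set of uniqueness, so their reproducing kernels span a dense subspace. Hence the operator is positive, and $\cK$ is positive semidefinite on all of $W\times W$.

Integrating $\cK$ against $\phi_i\otimes\phi_i$ and $\phi_j\otimes\phi_j$, we see that the $2\times2$ matrix with entries $\|\Xi(\phi_i,\phi_j)\|^2$ is positive semidefinite. Its determinant gives the assertion.
\end{proof}

\section{The Localization Theorem}\label{sec:loc}

In this section we analyze a sequence of theories in which the central term becomes negligible. The result is a statement about a function of one variable.

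\subsection{Statement of the theorem}

Fix $d$ and $\ell$. For each $n$, let $J_n$ be a normalized field of spin $\ell$ in some unitary conformal field theory on $\R^d$. Let $\cG_n$ be its function from Proposition~\ref{prop:block}, and suppose that its weights $(\alpha_n,\bar\alpha_n)$ converge to $(\alpha,\bar\alpha)$.

\begin{Theorem}{\rm(Localization Theorem)}\label{thm:loc}
Suppose that $\cG_n(\half,\half)\to\infty$. Then there are $\beta\geq\nu/2$ and a nonzero convergent series
\begin{equation}\label{eq:F}
F(u)=\sum_{h\,:\,(h,\beta)\in\Sigma}b_hk_h(u),\qquad b_h\geq0,\quad 0<u<1,
\end{equation}
such that
\begin{equation}\label{eq:f}
f(t):=(\sinh t)^{2\nu-4\alpha}F(\tanh^2t)
\end{equation}
is log-convex on $(0,\infty)$.
\end{Theorem}

\subsection{Passing to minimal twist}

We write $\bar u(\eps):=u(\eps,\eps)$, so that $\bar u(\eps)\sim4\eps^2$ as $\eps\to0$.

\begin{Lemma}\label{lem:limit}
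After passing to a subsequence, there are $\eps_n\to0$, constants $N_n>0$, a number $\beta\in[\nu/2,2\bar\alpha)$ and a nonzero series \eqref{eq:F} such that
\[ N_n^{-1}\,\cG_n\big(u,\bar u(\sigma\eps_n)\big)\longrightarrow\sigma^{2\beta}F(u), \]
locally uniformly in $(u,\sigma)\in(0,1)\times(0,\infty)$.
\end{Lemma}

\begin{proof}
Put $\chi_h:=k_h/k_h(\half)$. Since $u^{-h}k_h(u)$ is increasing,
\begin{equation}\label{eq:chi}
\chi_h(u)\leq(u/r)^h\chi_h(r)\qquad\text{for }u\leq r<1.
\end{equation}
We have
\[ \cG_n(u,\bar u)/\cG_n(\half,\half)=\int\chi_h(u)\chi_{\bar h}(\bar u)\,dm_n(h,\bar h) \]
for probability measures $m_n$ on $\Sigma\cup\{0\}$. By \eqref{eq:harnack}, these integrals are bounded uniformly in $n$ at every point $(r,r)$. By \eqref{eq:chi}, the $m_n$ are therefore tight, and the integrands are uniformly integrable. Along a subsequence, $m_n$ converges weakly to a probability measure $m$, and the integrals converge locally uniformly to
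\[ \cG_\infty(u,\bar u):=\int\chi_h(u)\chi_{\bar h}(\bar u)\,dm. \]
The point $0$ is isolated in $\Sigma\cup\{0\}$, and $m_n(\{0\})=1/\cG_n(\half,\half)\to0$. So $m$ is carried by $\Sigma$. The function $\cG_\infty$ inherits Proposition~\ref{prop:block}(b) and \eqref{eq:harnack}.

Let $\beta\geq\nu/2$ be the infimum of $\bar h$ on the support of $m$. For $\bar u\leq\half$, Proposition~\ref{prop:block}(b) and \eqref{eq:chi} give
\[
(1-\bar u)^{-2\bar\alpha}\cG_\infty(\half,1-\bar u)=\bar u^{-2\bar\alpha}\cG_\infty(\half,\bar u)\leq\bar u^{-2\bar\alpha}(2\bar u)^\beta .
\]
The left hand side tends to infinity as $\bar u\to0$, because every $\chi_{\bar h}$ with $\bar h>0$ does so at $1$. Hence $\beta<2\bar\alpha$.

Now let $m^\eps$ be the probability measure proportional to $\chi_{\bar h}(\bar u(\eps))\,m$, so that
\begin{equation}\label{eq:ratio}
\frac{\cG_\infty(u,\bar u(\sigma\eps))}{\cG_\infty(\half,\bar u(\eps))}=\int\chi_h(u)\,\frac{\chi_{\bar h}(\bar u(\sigma\eps))}{\chi_{\bar h}(\bar u(\eps))}\,dm^\eps .
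\end{equation}
Fix $\gamma>0$. By \eqref{eq:chi}, the region $\bar h\geq\beta+\gamma$ contributes $O(\eps^{2\beta+2\gamma})$ to the numerator on the left. The denominator is at least a positive multiple of $\eps^{2\beta+\gamma}$, since $m(\{\bar h<\beta+\gamma/2\})>0$. So this region is negligible as $\eps\to0$. On its complement, the quotient under the integral is $\sigma^{2\bar h}(1+o(1))$, uniformly.

By \eqref{eq:harnack}, $\int\chi_h(r)\,dm^\eps$ is bounded uniformly in $\eps$ for each $r<1$. As before, this gives tightness and uniform integrability in the variable $h$. Along a sequence $\eps_k\to0$, the measures $m^{\eps_k}$ thus converge to a probability measure $m^0$ on $\Sigma\cap\{\bar h=\beta\}$. The ratio \eqref{eq:ratio} then converges locally uniformly to $\sigma^{2\beta}F(u)$, where $F:=\int\chi_h\,dm^0$ is of the form \eqref{eq:F}.

Finally, for each $k$, choose $n_k$ so large that replacing $\cG_\infty$ by $\cG_{n_k}$ changes \eqref{eq:ratio} at $\eps=\eps_k$ by at most $1/k$, for $1/k\leq u\leq1-1/k$ and $1/k\leq\sigma\leq\eps_k^{-1/2}$. This is the required subsequence, with $N_{n_k}=\cG_{n_k}(\half,\bar u(\eps_k))$.
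\end{proof}

\subsection{Smearing in the transversal directions}

Put $p:=2\bar\alpha-\beta>0$. For a finite real measure $\phi$ with compact support in $(0,\infty)\times\R^{d-2}$, and for $z>0$, define
\[
I_\phi(z):=\iint\sigma^{-p}\,d\phi(\zeta_1,\xi_1)\,d\phi(\zeta_2,\xi_2),\qquad
\sigma:=\frac12\Big(\zeta_1+\zeta_2+\frac{|\xi_1-\xi_2|^2}{z}\Big).
\]

\begin{Lemma}\label{lem:ray}
For $z_1,z_2\in(0,1)$, the function
\[ M_\phi(z_1,z_2):=I_\phi(z_1+z_2)^2\,(z_1+z_2)^{-4\alpha}F(u(z_1,z_2)) \]
satisfies $M_\phi(z_1,z_2)^2\leq M_\phi(z_1,z_1)M_\phi(z_2,z_2)$.
\end{Lemma}

\begin{proof}
Choose $r_0,r$ with $z_1,z_2<r_0<r<1$. Let $\phi_{i,n}$ be the image of $\phi$ under
\[ (\zeta,\xi)\mapsto(z_i,\ \eps_n\zeta,\ \sqrt{\eps_n}\,\xi). \]
It is supported in $U$ for large $n$. On the support of $\phi_{i,n}\otimes\phi_{j,n}$, we have $|Z|=O(\sqrt{\eps_n})$, and \eqref{eq:rho} reads $\rho=\sigma\eps_n$ with $z=z_i+z_j$. Here $\sigma$ ranges over a fixed compact subset of $(0,\infty)$.

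Put $\Lambda_n:=N_n(2\eps_n)^{-4\bar\alpha_n}$. By \eqref{eq:norm} and Lemma~\ref{lem:limit},
\[
\Lambda_n^{-1}\la\Psi(z_i,z_j;\sigma\eps_n),\Psi(z_i,z_j;\sigma'\eps_n)\ra\longrightarrow(\sigma\sigma')^{-p}(z_i+z_j)^{-4\alpha}F(u(z_i,z_j)),
\]
locally uniformly in $\sigma,\sigma'$. The same formula at the points $z_i/r,z_j/r$ shows that the right hand side of \eqref{eq:error} is $O(\sqrt{\eps_n\Lambda_n})$. So we may replace $\Xi$ by $\Psi$ in the limit, and
\[ \Lambda_n^{-1}\|\Xi(\phi_{i,n},\phi_{j,n})\|^2\longrightarrow M_\phi(z_i,z_j). \]
The assertion now follows from Proposition~\ref{prop:cs}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:loc}]
We take $\phi=\phi_0\otimes\mathbf 1_{E_R}\,d\xi$. Here $E_R\subseteq\R^{d-2}$ is the ball of radius $R$, and
\[ \phi_0:=\sum_{i=0}^k(-1)^i\binom ki\delta_{1+i} \]
for a fixed integer $k\geq\nu$. The only purpose of $\phi_0$ is to make the transversal integral converge. For $y\geq0$, we have
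\[
g(y):=\iint(\zeta_1+\zeta_2+y)^{-p}\,d\phi_0\,d\phi_0=\frac1{\Gamma(p)}\int_0^\infty s^{p-1}e^{-s(2+y)}(1-e^{-s})^{2k}\,ds .
\]
Thus $g$ is positive and $O(y^{-p-2k})$, so $g(|\xi|^2)$ is integrable on $\R^{d-2}$. By dominated convergence,
\[
\lim_{R\to\infty}\frac{I_\phi(z)}{\operatorname{vol}(E_R)}=2^p\int_{\R^{d-2}}g(|\xi|^2/z)\,d\xi=C z^\nu
\]
with $C>0$. By Lemma~\ref{lem:ray}, the function
\[ M(z_1,z_2):=(z_1+z_2)^{2\nu-4\alpha}F(u(z_1,z_2)) \]
therefore satisfies $M(z_1,z_2)^2\leq M(z_1,z_1)M(z_2,z_2)$.

Substitute $z_j=\tanh t_j$. Then $u(z_1,z_2)=\tanh^2(t_1+t_2)$ and
\[ z_1+z_2=\frac{\sinh(t_1+t_2)}{\cosh t_1\cosh t_2}. \]
The factors $\cosh t_j$ cancel from the inequality, and we obtain
\[ f(t_1+t_2)^2\leq f(2t_1)f(2t_2). \]
Since $f$ is positive and continuous, it is log-convex.
\end{proof}

\section{The Gap Theorem}\label{sec:gap}

We now solve the one-dimensional problem, and we deduce bounds on four-point functions, three-point functions and central charges, in that order.

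\subsection{The one-dimensional problem}

\begin{Proposition}\label{prop:1d}
Let $\alpha\leq\nu$ and $\beta\geq\nu/2$, and let $F\neq0$ be of the form \eqref{eq:F}. Then the function \eqref{eq:f} is not log-convex.
\end{Proposition}

\begin{proof}
Suppose that $\log f$ is convex.

If $\beta<\nu$, then $F$ is a multiple of $k_\beta$ by the definition of $\Sigma$. The logarithmic singularity of $k_\beta$ gives
\[ \log f(t)-(2\nu-4\alpha)t=\log t+O(1)\qquad\text{as }t\to\infty. \]
But a convex function that is $o(t)$ is nonincreasing, a contradiction.

If $\beta\geq\nu$, then $F=\sum_{j\geq0}b_{h+2j}k_{h+2j}$ for some $h\geq\nu$ with $b_h>0$. As $t\to0$, we have
\[ f(t)\sim b_h\,t^{2(\nu+h-2\alpha)}, \]
and the exponent is nonnegative. It cannot be positive, because a convex function on $(0,\infty)$ is bounded below near $0$. So $h=\alpha=\nu$. Since $k_{\nu+1}$ does not occur in $F$, we find
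\[
f(t)=b_\nu(\cosh t)^{-2\nu}\big(1+\tfrac\nu2t^2+O(t^4)\big)=b_\nu\big(1-\tfrac\nu2t^2+O(t^4)\big).
\]
As $\nu>0$, this contradicts $f(t)^2\leq f(0+)f(2t)$ for small $t$.
\end{proof}

\begin{Example}
The central term $F=1$, which the proposition excludes, gives $f=(\sinh t)^{2\nu-4\alpha}$. This is log-convex precisely if $\alpha\geq\nu/2$, which is the unitarity bound for scalars.

For the field $\varphi\cdot\varphi$ made of $N$ free scalars, we have $\alpha=\nu$, and the connected four-point function is proportional to $1/N$. The formal limit $N\to0$ gives $F=u^\nu+u^\nu(1-u)^{-\nu}$ and $f=1+(\cosh t)^{-2\nu}$. This is the borderline case at the end of the proof.
\end{Example}

\begin{Theorem}{\rm(Four-point bound)}\label{thm:four}
For every $d\geq3$ and $\ell\geq0$, there are $\delta,B>0$ with the following property. In every unitary conformal field theory on $\R^d$, every normalized field of spin $\ell$ and twist at most $d-2+\delta$ satisfies
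\[ \cG(\half,\half)\leq B. \]
\end{Theorem}

\begin{proof}
Otherwise there are fields $J_n$ of twist at most $d-2+1/n$ with $\cG_n(\half,\half)\geq n$. Along a subsequence, their weights converge, with $\alpha\leq\nu$. Theorem~\ref{thm:loc} then contradicts Proposition~\ref{prop:1d}.
\end{proof}

\subsection{Three-point functions}

So far we have controlled only one component of one field. The next step removes both restrictions.

\begin{Corollary}\label{cor:three}
Let $J_1,J_2,J_3$ be normalized fields of spin at most $\ell$ and twist at most $d-2$. On every compact set of triples of distinct points, all components of $\la J_1J_2J_3\ra$ are bounded by a constant that depends only on $d$, $\ell$ and the compact set.
\end{Corollary}

\begin{proof}
Let $X=(\frac14,\frac14,0)$ and $\xi:=A_1(X)A_2(\theta X)\Omega$. Then
\[ 2^D\xi=2^{\Delta_1+\Delta_2}A_1(2X)A_2(2\theta X)\Omega. \]
By \eqref{eq:cs0}, \eqref{eq:norm}, \eqref{eq:harnack} and Theorem~\ref{thm:four}, the norm of this vector is bounded in terms of $d$ and $\ell$.

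The stabilizer of $X$ and $\theta X$ in $\fg$ contains a copy of $\mathfrak{so}(d,\C)$. It acts on the components of $J_1(X)J_2(\theta X)\Omega$ through the tensor product of the two spin representations. The rotation of the plane $x=0$ that fixes both points turns in opposite senses at these points. So $\xi$ corresponds to the tensor product of a highest and a lowest weight vector. Such a tensor is cyclic. Every component of $J_1(X)J_2(\theta X)\Omega$ is therefore of the form $Y\xi$, for an element $Y$ of the enveloping algebra that depends only on $d$, the spins and the component. By Lemma~\ref{lem:energy}, all these components are bounded.

Fix a point $X'$ outside the closed unit ball. Then $\la J_1(X)J_2(\theta X)J_3(X')\ra$ is the scalar product of such a vector with $\iota(J_3(X'))\Omega$. The norm of the latter is fixed by the normalization and the weights of $J_3$, so it is bounded as well. Since the conformal group is transitive on triples of distinct points, the assertion follows from covariance.
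\end{proof}

\subsection{Central charges}

A \emph{stress tensor} is a nonzero conserved field $T$ of spin $2$ that satisfies the Ward identities for the conformal group. We use only one of them: the flux of $(w-x)^\mu T_{\mu\lambda}(w)$ through a small sphere around $x$ acts on $T(x)$ as multiplication by $\pm d$.

A \emph{current} for a real Lie algebra $\fk$ is a linear map $a\mapsto J^a$ from $\fk$ to the conserved fields of spin $1$. We require that the flux of $J^a$ through a small sphere around $x$ turns $J^b(x)$ into $J^{[a,b]}(x)$, up to a conventional phase. We put
\[ C_T:=\|T_{\bar z\bar z}(0)\Omega\|^2,\qquad\|a\|_J:=\|J^a_{\bar z}(0)\Omega\|. \]
If $\fk$ is compact and simple, invariance gives $\|a\|_J^2=C_J\,\kappa(a,a)$. These definitions differ from the usual ones by positive factors that depend only on $d$.

\begin{Theorem}{\rm(Gap Theorem)}\label{thm:gap}
For every $d\geq3$ there is a constant $B_d$ such that, in every unitary conformal field theory on $\R^d$,
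\[ C_T\geq B_d^{-2}\qquad\text{and}\qquad\|[a,b]\|_J\leq B_d\,\|a\|_J\|b\|_J \]
for every stress tensor and every current. If $\fk$ is compact and simple and $J\neq0$, then $C_J\geq2B_d^{-2}$.
\end{Theorem}

\begin{proof}
Fix two points $x,y$ and a sphere around $x$ that does not enclose or meet $y$. By Corollary~\ref{cor:three}, the function $\la T(w)T(x)T(y)\ra$ is $O(C_T^{3/2})$ for $w$ on the sphere, with a constant that depends only on $d$. By the Ward identity, a fixed integral of this function over the sphere equals $\pm d\,\la T(x)T(y)\ra$. Hence $C_T\leq B_dC_T^{3/2}$.

In the same way, with $c:=[a,b]$, the flux of $\la J^a(w)J^b(x)J^c(y)\ra$ gives
\[ \|c\|_J^2\leq B_d\,\|a\|_J\|b\|_J\|c\|_J . \]
If $\fk$ is compact and simple, choose a basis $a,b,e$ of the subalgebra $\mathfrak{su}(2)$ of a long root, with $[a,b]=2e$ and $\kappa(a,a)=\kappa(b,b)=\kappa(e,e)=2$. Then $2\sqrt{2C_J}\leq2B_dC_J$, which is the last assertion.
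\end{proof}

\section{Finite Schwinger terms}\label{sec:sug}

In Sugawara's model \cite{Su}, the currents exist at a fixed time, and their central term is a finite constant $S$. Such a theory is not conformal for $d\geq3$, and its central term is negligible at short distances. Here the Cauchy--Schwarz estimate of \cite[\S3.4]{JN} can be used without modification.

Let $s=d-1$. Consider symmetric operators $H$, $P$ and $Q^a(f)$ on a common invariant dense domain containing a unit vector $\Omega$. Here $a=1,2,3$, and $Q^a(f)$ is linear in $f\in C_c^\infty(\R^s,\R)$. We assume the following.
\begin{itemize}
\item[(S1)] $[Q^a(f),Q^b(g)]=i\epsilon_{abc}Q^c(fg)$ and $[P,Q^a(f)]=iQ^a(\partial_1f)$.
\item[(S2)] $H_\pm:=H\pm P\geq0$. For $Q=Q^3(f)$, the unitaries $e^{itQ}$ preserve the domain, and
\[ e^{-itQ}H_\pm e^{itQ}=H_\pm+it[H_\pm,Q]+\half t^2S\|\nabla f\|_2^2 . \]
\item[(S3)] There is a finite measure $\varrho\neq0$ on $[0,\infty)$ such that, for $j=0,1$,
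\[
\la Q^a(f)\Omega,H^jQ^b(g)\Omega\ra=\delta_{ab}\iint|p|^2(|p|^2+m^2)^{(j-1)/2}\,\hat f(p)^*\hat g(p)\,dp\,d\varrho(m).
\]
\end{itemize}
The last condition is the K\"all\'en--Lehmann representation for a conserved current with a finite Schwinger term.

\begin{Proposition}
For $d\geq3$, the conditions {\rm(S1)--(S3)} are inconsistent.
\end{Proposition}

\begin{proof}
By (S2), the expectation of the right hand side is a nonnegative quadratic polynomial in $t$. Hence
\[ \la\psi,i[H_\pm,Q]\psi\ra^2\leq2S\|\nabla f\|_2^2\,\|\psi\|^2\la\psi,H_\pm\psi\ra. \]
Subtracting the two commutators, we obtain
\begin{equation}\label{eq:sug}
\la\psi,Q^3(\partial_1f)\psi\ra^2\leq2S\|\nabla f\|_2^2\,\|\psi\|^2\la\psi,H\psi\ra .
\end{equation}

Let $\omega(f,g):=\varrho([0,\infty))\int|p|\,\hat f^*\hat g\,dp$. Choose $g\neq0$, and choose $f$ such that $h:=\partial_1f$ equals $1$ near the support of $g$. Spreading out $f$ by a dilation makes $\omega(g^2,h)$ arbitrarily small, so we may assume that $\omega(g^2,h)<2\omega(g,g)$.

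Put $g_r=g(\cdot/r)$, $h_r=h(\cdot/r)$, $f_r=rf(\cdot/r)$ and $\psi_\pm:=(Q^1(g_r)\pm iQ^2(g_r))\Omega$. By (S1) and (S3), as $r\to0$,
\begin{align*}
\sum_\pm\pm\la\psi_\pm,Q^3(h_r)\psi_\pm\ra
&=\|\psi_+\|^2+\|\psi_-\|^2-2\la Q^3(g_r^2)\Omega,Q^3(h_r)\Omega\ra\\
&=r^{s-1}\big(4\omega(g,g)-2\omega(g^2,h)+o(1)\big).
\end{align*}
On the other hand, $\|\nabla f_r\|_2^2=O(r^s)$, $\|\psi_\pm\|^2=O(r^{s-1})$ and $\la\psi_\pm,H\psi_\pm\ra=O(r^{s-2})$. By \eqref{eq:sug}, the same sum is $O(r^{3(s-1)/2})$. This is a contradiction for $s\geq2$.
\end{proof}

\appendix

\section{Proof of the twist bound}\label{app}

We use the classification of unitary lowest weight modules of $\mathfrak{so}(d,2)$ \cite{EHW,Mi}. Consider a nontrivial irreducible one. Let $\Delta_0$ be its lowest $D$-eigenvalue, and let $(\ell_1,\ldots,\ell_{\lfloor d/2\rfloor})$ be the integral highest weight of $\SO(d)$ on the corresponding eigenspace. There are two cases.
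\begin{itemize}
\item If $\ell_1=0$, then $\Delta_0\geq\nu$. The module is the polynomial ring $\C[P]$ in the translations if $\Delta_0>\nu$, and it is $\C[P]/(P^2)$ if $\Delta_0=\nu$.
\item If $\ell_1\geq1$, then $\Delta_0\geq\ell_1+d-1-q$, where $q$ is the number of indices $i$ with $|\ell_i|=\ell_1$.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:twist}]
In the first case, the transversal translations have weight $(\half,\half)$, and $P^2$ has weight $(1,1)$. So the trace of $y^{L_0}\bar y^{\bar L_0}$ is a function of $y\bar y$ divided by $(1-y)(1-\bar y)$. It follows that all lowest weight vectors for $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ have $h=\bar h\geq\Delta_0/2\geq\nu/2$.

In the second case, let $V_0$ be the subspace of the lowest $D$-eigenspace on which $2L_0$ takes its least value $\Delta_0-\ell_1$. It is the irreducible $\SO(d-2)$-module of highest weight $(\ell_2,\ell_3,\ldots)$. The whole module is generated from $V_0$ by two kinds of operators:
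\begin{itemize}
\item the translations along the plane, which are $\SO(d-2)$-invariant and do not lower $L_0$;
\item the transversal translations and the null rotations that raise $L_0$, which are $\SO(d-2)$-vectors and raise $2L_0$ by $1$.
\end{itemize}
The space $V_0\otimes(\C^{d-2})^{\otimes k}$ contains a nonzero invariant vector only if $k\geq\sum_{i\geq2}|\ell_i|$, and this sum is at least $q-1$. Every invariant weight vector therefore satisfies
\[ 2h\geq\Delta_0-\ell_1+q-1\geq d-2. \]
The same argument applies to $\bar h$.
\end{proof}

\end{document}
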